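\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Sp}{\mathbb S}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Optimal constants for the Laplacian with weights]
{Optimal constants in upper bounds for the spectrum of the Laplacian with weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colbois and El Soufi bounded the normalized eigenvalues of the Laplacian with a mass density by $A_nk^{2/n}+B_n|M|_{g_0}^{2/n}$, uniformly in the conformal class of a metric $g_0$ with $Ric\ge-(n-1)$. We show that $B_n$ can be taken arbitrarily close to $(n-1)^2/4$, with $A_n$ linear in $n$. Both statements are optimal. On surfaces of genus $\gamma$ we also find the optimal coefficient of $k$. It follows that the supremum of $\lambda_k\cdot\mathrm{Area}$ is asymptotic to $\pi\gamma$ when $\gamma/k\to\infty$, and to $8\pi k$ when $\gamma/k\to0$. We prove a Weyl law for the conformal spectrum in every dimension, and we answer negatively a question of Colbois and El Soufi on conformal bounds with a conductivity.
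\end{abstract}

\maketitle

\section{Introduction}

Consider a compact connected Riemannian manifold $(M,g)$ of dimension $n\ge2$, with or without boundary, carrying two positive continuous functions: a mass density $\rho$ and a conductivity $\sigma$. We write $v_g$ for the Riemannian measure and $|M|_g$ for the volume. For $k\ge0$, put
$$
\mu_k^g(\rho,\sigma)=\inf_{E}\ \sup_{u\in E\setminus\{0\}}\frac{\int_M|\nabla u|^2\sigma\,v_g}{\int_Mu^2\rho\,v_g},
\qquad
\bar\mu_k^g(\rho,\sigma)=\mu_k^g(\rho,\sigma)\int_M\rho\,v_g,
$$
where $E$ runs over the $(k+1)$-dimensional subspaces of $H^1(M)$. The numbers $\mu_k^g(\rho,\sigma)$ are the Neumann eigenvalues of $-\rho^{-1}\mathrm{div}(\sigma\nabla\,\cdot\,)$. For $\rho=\sigma=1$ they are the eigenvalues $\lambda_k(M,g)$ of the Laplacian, and on a surface $\bar\mu_k^g(\rho,1)=\lambda_k(M,\rho g)|M|_{\rho g}$.

\smallskip
Suppose that $M$ is a bounded domain in a complete manifold $(\tilde M,g_0)$ with $Ric_{g_0}\ge-(n-1)g_0$, and that $g$ is conformal to $g_0$. Extending results of Korevaar \cite{Kor}, Grigor'yan, Netrusov and Yau \cite{GNY} and Hassannezhad \cite{Has}, Colbois and El Soufi \cite[Theorem 4.1]{CE} proved that
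\begin{equation}\label{CEbound}
\mu_k^g(\rho,1)\,|M|_g^{\frac2n}\le A_nk^{\frac2n}+B_n|M|_{g_0}^{\frac2n}
\end{equation}
for every density $\rho$ of mean value $1$. For $g=g_0$ they obtained the same bound for $\mu_k^g(1,\sigma)$, with $\sigma$ of mean value $1$ \cite[Theorem 4.2]{CE}. The constants come from covering arguments and are not specified. We address three questions, the last of which is left open in \cite{CE}.

\begin{enumerate}
\item How small can $A_n$ and $B_n$ be?
\item What are the exact asymptotics of the extremal eigenvalues, when either $k$ or the genus is large?
\item Does \eqref{CEbound} hold for $\mu_k^g(1,\sigma)$ in the whole conformal class?
\end{enumerate}

Question (1) is the subject of Section \ref{above}. Under the hypotheses of \eqref{CEbound}, Theorem \ref{main} gives, for every $\varepsilon\in(0,1]$,
\begin{equation}\label{intro1}
\mu_k^g(\rho,1)\,|M|_g^{\frac2n}\le C_\varepsilon\,n\,k^{\frac2n}+(1+\varepsilon)\frac{(n-1)^2}4\,|M|_{g_0}^{\frac2n},
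\end{equation}
where $C_\varepsilon$ does not depend on the dimension. The estimate for $\mu_k^{g_0}(1,\sigma)$ holds with the same constants (Theorem \ref{cond}). Neither the factor $n$ nor the number $(n-1)^2/4$ can be lowered, and $\varepsilon=0$ is impossible when $n=2$ (Proposition \ref{optimal}). For $g=g_0$ and constant weights, the number $(n-1)^2/4$ is familiar from Cheng's comparison theorem \cite{Ch}. The point of \eqref{intro1} is that it survives arbitrary changes of the density and of the conformal factor.

\smallskip
For Question (2), let $\Lambda_k(\gamma)$ be the supremum of $\lambda_k(M,g)|M|_g$ over all metrics on the closed orientable surface of genus $\gamma$. Karpukhin, Nadirashvili, Penskoi and Polterovich proved that $\Lambda_k(0)=8\pi k$ \cite{KNPP} and deduced that $\Lambda_k(\gamma)\le8\pi k\lfloor\frac{\gamma+3}2\rfloor$ \cite{KNPP2}. An inequality of Caniato \cite[Theorem 1.4]{Can} implies $\Lambda_k(\gamma)\le16\pi k+8\pi(\gamma-1)$. On a torus of reduced modulus $a+ib$, Kang \cite[Theorem 1.2]{Kang} obtained the bound $8\pi k+\frac{2\pi^2}b\lceil\frac k2\rceil$. For $k=1$ and large $\gamma$, the method of Yang and Yau \cite{YY} gives the coefficient $4\pi$ in front of $\gamma$. This was lowered by Karpukhin and Vinokurov \cite{KV}, and then by Ros \cite{Ros} to $4(3-\sqrt5)\pi\approx3.06\,\pi$, the best earlier value known to us.

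We prove (Theorem \ref{surf}) that
\begin{equation}\label{intro2}
\Lambda_k(\gamma)\le8\pi\big(\sqrt k+7\sqrt\gamma\big)^2
\end{equation}
and that, for $\gamma\ge2k$ and a universal constant $C$,
\begin{equation}\label{intro3}
\Lambda_k(\gamma)\le\pi\gamma\Big(1+\frac C{\log^2(\gamma/k)}\Big).
\end{equation}
The theorem also covers non-orientable surfaces and surfaces with boundary. Both leading terms match known lower bounds, so that (Corollary \ref{asympt})
$$
\Lambda_k(\gamma)\sim8\pi k\quad\text{as }\frac\gamma k\to0,
\qquad\qquad
\Lambda_k(\gamma)\sim\pi\gamma\quad\text{as }\frac\gamma k\to\infty .
$$
In particular, $\Lambda_1(\gamma)/\gamma$ converges to $\pi$. In dimension $n\ge3$ we show that the conformal eigenvalues introduced in \cite{CE03} obey a Weyl law whose constant depends only on $n$ (Theorem \ref{weyl}).

\smallskip
The answer to Question (3) is negative in every conformal class. Theorem \ref{main} bounds $\mu_k^g(\rho,\sigma)$ in terms of the $L^{\frac n{n-2}}$-norm of $\sigma$, and Theorem \ref{negative} shows that no smaller exponent will do, even when $\rho=1$.

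\smallskip
Two problems are not solved here. We do not know whether \eqref{intro2} can be replaced by $8\pi k+C\gamma$, as the conjecture of Kao, Lai and Osting \cite{KLO} predicts for tori. For $n\ge3$, we determine the constant of the Weyl law only up to a universal factor.

\section{Preliminary results}\label{prelim}

In this section and the next, $(\tilde M,g_0)$ is a complete manifold of dimension $n\ge2$ with $Ric_{g_0}\ge-(n-1)g_0$, and $M\subset\tilde M$ is a compact connected domain with $C^1$ boundary. The case where $M=\tilde M$ is closed is included. The distance $d$ and the open balls $B(x,r)$ are those of $(\tilde M,g_0)$.

Let $\omega_n$ be the volume of the Euclidean unit ball and $v(t)$ that of a ball of radius $t$ in the hyperbolic space $\mathbb H^n$. From $t\le\sinh t\le te^t$ and $\Gamma(\frac n2+1)\ge(\frac n{2e})^{n/2}$ we get
\begin{equation}\label{vol}
\omega_nt^n\le v(t)\le\omega_nt^ne^{nt},\qquad n\,\omega_n^{\frac2n}\le2\pi e .
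\end{equation}

\subsection{Partitions of unity}
By a \emph{quadratic partition} of $M$ we mean a measurable family $\varphi=(\varphi_y)_{y\in Y}$ of uniformly bounded, uniformly Lipschitz functions, indexed by a finite measure space $(Y,dy)$, such that $\int_Y\varphi_y^2\,dy=1$ on $M$. Its energy density is
$$e_g(\varphi)=\int_Y|\nabla\varphi_y|_g^2\,dy .$$

Averaging the variational principle over a family of functions is an idea of Kr\"oger \cite{Kro}; Caniato \cite{Can} uses it with families built from holomorphic maps. The version below only asks that each function live on a set of small mass. The overlaps play no role.

\begin{lemma}\label{small}
Let $k\ge1$, $0<\theta<1$, and let $\nu$ be the probability measure proportional to $\rho\,v_g$. If $\varphi$ is a quadratic partition such that $\nu(\{\varphi_y\ne0\})\le\theta^2/k$ for every $y$, then
$$(1-\theta)\,\bar\mu_k^g(\rho,\sigma)\le\int_Me_g(\varphi)\,\sigma\,v_g .$$
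\end{lemma}

\begin{proof}
Let $u_0,\dots,u_{k-1}$ be eigenfunctions for the first $k$ eigenvalues, orthonormal in $L^2(\nu)$. For every $y$,
$$
\int_M|\nabla\varphi_y|^2\sigma\,v_g\ge\bar\mu_k^g(\rho,\sigma)\Big(\int_M\varphi_y^2\,d\nu-\sum_{j<k}\Big(\int_M\varphi_yu_j\,d\nu\Big)^2\Big).
$$
After integration in $y$, the factor in parentheses becomes $1-\iint K\,\Pi\,d\nu\,d\nu$, where
$$K(x,x')=\int_Y\varphi_y(x)\varphi_y(x')\,dy,\qquad\Pi(x,x')=\sum_{j<k}u_j(x)u_j(x').$$
The norm of $\Pi$ in $L^2(\nu\otimes\nu)$ is $\sqrt k$. By the Cauchy--Schwarz inequality,
$$K(x,x')^2\le\int_Y\varphi_y(x)^2\,\mathbf 1_{\{\varphi_y\ne0\}}(x')\,dy,$$
so that $\iint K^2\,d\nu\,d\nu\le\theta^2/k$. Hence $\iint K\,\Pi\,d\nu\,d\nu\le\theta$.
\end{proof}

Next we assemble Cheng's test functions \cite{Ch} into a map from $M$ to the unit sphere of $L^2$, in the manner of Besson, Courtois and Gallot \cite{BCG}.

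\begin{lemma}\label{cheng}
For every $R>0$ there is a quadratic partition $\varphi$ of $M$, indexed by points $y\in\tilde M$, such that $\varphi_y$ vanishes outside $B(y,R)$ and, almost everywhere,
$$e_{g_0}(\varphi)\le\beta(R):=\frac{(n-1)^2}4\Big(1+\frac{162}{R^2}\Big).$$
\end{lemma}

\begin{proof}
Let $\lambda$ be the first Dirichlet eigenvalue of a ball of radius $R$ in $\mathbb H^n$, and let $F\ge0$ be the corresponding radial eigenfunction, extended by zero to $[R,\infty)$. On $(0,R)$ we have $F'\le0$ and $F''+(n-1)\coth t\,F'=-\lambda F$.

Along a minimizing geodesic issuing from $x\in M$, the polar volume density $J$ satisfies $J'/J\le(n-1)\coth t$. An integration by parts therefore gives $\int_0^aF'^2J\,dt\le\lambda\int_0^aF^2J\,dt$ for every $a\le R$ below the cut distance. Integrating over the directions, we find
$$\int_{\tilde M}F'(d(x,y))^2\,dy\le\lambda Z(x),\qquad Z(x):=\int_{\tilde M}F(d(x,y))^2\,dy,$$
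where $dy=v_{g_0}$. The function $Z$ is positive and Lipschitz on $M$. For $y$ in the $R$-neighborhood $Y$ of $M$, put $F_y=F(d(\cdot,y))$ and $\varphi_y=Z^{-1/2}F_y$. This is a quadratic partition, and
$$e_{g_0}(\varphi)=\frac1Z\int_Y|\nabla F_y|^2\,dy-\frac{|\nabla Z|^2}{4Z^2}\le\lambda .$$

It remains to bound $\lambda$. If $w$ is supported in $[R/2,R]$, the radial function $w(t)(\sinh t)^{-\frac{n-1}2}$ has Rayleigh quotient
$$\frac1{\int w^2}\int\Big[w'^2+\Big(\frac{(n-1)^2}4+\frac{(n-1)(n-3)}{4\sinh^2t}\Big)w^2\Big].$$
Taking $w=\sin(2\pi t/R)$ on this interval, we obtain
$$\lambda\le\frac{4\pi^2}{R^2}+\frac{(n-1)^2}4\Big(1+\frac4{R^2}\Big)\le\beta(R),$$
since $16\pi^2+4<162$.
\end{proof}

\subsection{Localization of potentials}
This subsection is needed only for Theorem \ref{surf}(i) and Theorem \ref{weyl}. Given a compact manifold $(D,g)$ and $V\in L^\infty(D)$, let $\ind(D,g,V)$ be the maximal dimension of a subspace of $H^1(D)$ on which $\int_D(|\nabla u|^2-Vu^2)v_g$ is negative definite. This index is additive over connected components. It does not increase when $D$ is enlarged and $V$ is extended by zero, as one sees by restricting functions to $D$. It is at most $k$ when $V=\mu_k^g(\rho,1)\rho$.

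We shall use the following known results, in which $V$ may change sign.

\begin{thm}\label{known}
Let $(\Sigma,g)$ be closed and connected, and let $V\in L^\infty(\Sigma)$ satisfy $\ind(\Sigma,g,V)\le k$.

\noindent(i) \emph{(\cite{GNS}; see also \cite[Section 2.2]{KNPP2})} One has $\int_\Sigma Vv_g\le\sup_\rho\bar\mu_k^g(\rho,1)$.

\noindent(ii) \emph{(\cite{KNPP}, \cite{Kar})} This supremum is at most $8\pi k$ if $\Sigma$ is the $2$-sphere, and at most $8\pi k+4\pi$ if $\Sigma$ is the projective plane.
\end{thm}

For $k=0$ the conclusion is $\int_\Sigma Vv_g\le0$, which follows by testing with constants.

Kang \cite[Section 3]{Kang} cuts a torus along one circle, absorbs a cutoff function into the potential, and applies Theorem \ref{known}. We follow this scheme, but the cut is chosen at random, by a ball-carving procedure that is standard in metric geometry \cite{CCGGP,LN}. The loss is then only of the order of the square root of the total mass.

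\begin{prop}\label{loc}
Assume that $M=\tilde M$ is closed. Let $g$ be a metric of volume $1$ conformal to $g_0$, let $V\ge0$ be bounded with $\Lambda:=\int_MVv_g>0$, and let $0<r\le1$ and $\delta>0$. There exist a compact smooth domain $D\subset M$, each of whose components lies in a ball of radius $r$, and $V'\in L^\infty(D)$, such that $\ind(D,g,V')\le\ind(M,g,V)$ and
$$\int_DV'v_g\ge\Lambda-4\kappa\,|M|_{g_0}^{\frac1n}\sqrt\Lambda-\delta .$$
Here $\kappa=\coth(r/2)$ if $n=2$. If $n\ge3$, then $\kappa=c_n/r$ with $c_n$ depending only on $n$.
\end{prop}

\begin{proof}
Let $y_1,y_2,\dots$ be independent random points, uniformly distributed with respect to $v_{g_0}$. Put
$$h_i=\min\Big\{r-d(\cdot,y_i),\ \min_{j<i}\big(d(\cdot,y_j)-r\big)\Big\},\qquad h=\sup_i\max\{h_i,0\}.$$
The function $h$ is $1$-Lipschitz, and $\{h>0\}$ is the disjoint union of the open sets $\{h_i>0\}\subset B(y_i,r)$.

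Fix $x\in M$ and $0<s<r$. The first point $y_i$ that falls in $B(x,r+s)$ is uniformly distributed in this ball. If it belongs to $B(x,r-s)$, then $h_i(x)\ge s$. By the Bishop--Gromov inequality,
\begin{equation}\label{pad}
\mathbb P\big(h(x)<s\big)\le1-\frac{v(r-s)}{v(r+s)}\le2\kappa s .
\end{equation}
Let us justify the last step. For $n=2$ we have $v(t)=4\pi\sinh^2(t/2)$, and the middle term equals $4ab/(a+b)^2\le4b/a$, where $a=\tanh(r/2)$ and $b=\tanh(s/2)\le s/2$. For $n\ge3$ and $s\le r/2$, use that $tv'(t)/v(t)$ is bounded on $(0,\frac32]$; for $s>r/2$ it suffices that $c_n\ge1$. The bound $2\kappa s$ for the probability also holds for $s\ge r$, since it then exceeds $1$.

For $w>0$, integrating \eqref{pad} against $-\frac d{ds}\sech^2(s/w)$ gives
$$\mathbb E\,\sech^2\big(h(x)/w\big)\le2\kappa w .$$
Write $g=\phi^2g_0$ and take $w=|M|_{g_0}^{1/n}\Lambda^{-1/2}$. H\"older's inequality gives $\int_M\phi^{n-2}v_{g_0}\le|M|_{g_0}^{2/n}$, so the measure $\mathfrak m=Vv_g+w^{-2}\phi^{n-2}v_{g_0}$ has mass at most $2\Lambda$. We may therefore fix a realization of $h$ with $\int_M\sech^2(h/w)\,d\mathfrak m\le4\kappa w\Lambda$. For small $\eta>0$, the function $H=(h-\eta)_+/w$ then satisfies
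\begin{equation}\label{cost}
\int_M\sech^2H\,d\mathfrak m\le4\kappa\,|M|_{g_0}^{\frac1n}\sqrt\Lambda+\delta .
\end{equation}

Choose a compact smooth domain $D\subset\{h>0\}$ whose interior contains $\{h\ge\eta\}$, and put
$$f=\arctan(\sinh H),\qquad V'=V\sin^2f-|\nabla f|_g^2 .$$
Both functions vanish outside $D$. Since $\cos f=\sech H$ and $|\nabla f|_{g_0}\le w^{-1}\sech H$, the difference
$$\Lambda-\int_DV'v_g=\int_M\big(V\cos^2f+|\nabla f|_g^2\big)v_g$$
is bounded by \eqref{cost}. Finally, if $u\in H^1(D)$, then $u\sin f$ extends by zero to a function in $H^1(M)$. The identity $|\nabla(u\sin f)|^2+|\nabla(u\cos f)|^2=|\nabla u|^2+u^2|\nabla f|^2$ gives
$$\int_M\big(|\nabla(u\sin f)|^2-V(u\sin f)^2\big)v_g\le\int_D\big(|\nabla u|^2-V'u^2\big)v_g .$$
Thus $u\mapsto u\sin f$ maps any negative definite subspace injectively onto a negative definite subspace, which proves the inequality between the indices.
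\end{proof}

\section{Bounding the eigenvalues from above}\label{above}

\subsection{Upper bounds under a Ricci curvature assumption}
For $\varepsilon\in(0,1]$ we put $C_\varepsilon=\exp(250/\sqrt\varepsilon)$. The number $250$ has not been optimized.

\begin{thm}\label{main}
Let $M$ be a compact connected domain with $C^1$ (possibly empty) boundary in a complete manifold $(\tilde M,g_0)$ of dimension $n\ge2$ with $Ric_{g_0}\ge-(n-1)g_0$. For every metric $g$ on $M$ conformal to $g_0$, all weights $\rho,\sigma$, every $k\ge1$ and every $\varepsilon\in(0,1]$,
$$
\bar\mu_k^g(\rho,\sigma)\le\|\sigma\|_{L^{\frac n{n-2}}(M,g)}\Big(C_\varepsilon\,n\,k^{\frac2n}+(1+\varepsilon)\frac{(n-1)^2}4\,|M|_{g_0}^{\frac2n}\Big),
$$
the norm being the supremum when $n=2$.
\end{thm}

The choice $\sigma=1$ gives \eqref{intro1}. The norm of $\sigma$ used here already appears in \cite{CES}, with a constant depending on the conformal class.

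\begin{thm}\label{cond}
With $M$, $g_0$, $k$ and $\varepsilon$ as above, every conductivity with $\fint_M\sigma\,v_{g_0}=1$ satisfies
$$\mu_k^{g_0}(1,\sigma)\le C_\varepsilon\,n\Big(\frac k{|M|_{g_0}}\Big)^{\frac2n}+(1+\varepsilon)\frac{(n-1)^2}4 .$$
\end{thm}

In both proofs we take $\theta=\varepsilon/4$ and $R=18/\sqrt\varepsilon$. Then
\begin{equation}\label{choice}
\frac{\beta(R)}{1-\theta}\le(1+\varepsilon)\frac{(n-1)^2}4,\qquad\frac{3500\,e^{13R}}{\theta^2(1-\theta)}\le C_\varepsilon .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
We first remove the places where the mass concentrates, at a cost depending on $k$ and not on the volume. Lemma \ref{cheng} then takes care of what remains. Let $\nu$ be the probability measure proportional to $\rho\,v_g$, regarded as a measure on $\tilde M$, and put
$$L=9^ne^{9nR/2},\qquad m=\frac{\theta^2}{kL}.$$

\smallskip\noindent\emph{Selection of balls.}
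For $r\le R$, every ball $B(x,2r)$ is covered by at most $L$ balls of radius $r$. Indeed, take a maximal $r$-separated subset of $B(x,2r)$. The balls $B(z,r/2)$ centered at its points are disjoint and lie in $B(x,5r/2)\subset B(z,9r/2)$. By the Bishop--Gromov inequality and \eqref{vol}, there are at most $v(9r/2)/v(r/2)\le L$ of them.

Start from $\nu_0=\nu$ and suppose that $\nu_{i-1}$ has been defined. If every ball of radius $R$ has $\nu_{i-1}$-mass at most $m$, we stop. Otherwise, consider the function $r\mapsto\max_x\nu_{i-1}(B(x,r))$. It is continuous and tends to $0$ with $r$, because $\nu_{i-1}$ has compact support and bounded density, and distance spheres have measure zero. So there is a ball $B_i=B(x_i,r_i)$ with $0<r_i<R$ such that
$$\nu_{i-1}(B_i)=m=\max_x\nu_{i-1}(B(x,r_i)).$$
Let $\nu_i$ be the restriction of $\nu_{i-1}$ to the complement of $B_i$. Each step removes the mass $m$, so the process stops after $N\le1/m$ steps (possibly $N=0$). By construction,
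\begin{equation}\label{mass}
\nu_{i-1}(B(x_i,2r_i))\le Lm=\frac{\theta^2}k,\qquad\nu_N(B(y,R))\le m\le\frac{\theta^2}k
\end{equation}
for all $i\le N$ and all $y\in\tilde M$.

\smallskip\noindent\emph{The partition.}
Put $\chi_i=\min\{1,(2-d(x_i,\cdot)/r_i)_+\}$ and $f_i=\frac\pi2\chi_i^{n/2}$, and define
$$\psi_0=1,\qquad\psi_i=\psi_{i-1}\cos f_i,\qquad\xi_i=\psi_{i-1}\sin f_i\qquad(1\le i\le N).$$
Then $\xi_1^2+\dots+\xi_N^2+\psi_N^2=1$. If $\varphi$ is the partition of Lemma \ref{cheng}, the functions $\xi_1,\dots,\xi_N$ (each with weight one) and $(\psi_N\varphi_y)_{y\in Y}$ form a quadratic partition $\Phi$ of $M$.

The function $\psi_i$ vanishes on $B_1\cup\dots\cup B_i$, and $f_i$ vanishes outside $B(x_i,2r_i)$. By \eqref{mass}, $\Phi$ satisfies the hypothesis of Lemma \ref{small}.

\smallskip\noindent\emph{The energy.}
In this step gradients and norms refer to $g_0$. We have
$$|\nabla\xi_i|^2+|\nabla\psi_i|^2=|\nabla\psi_{i-1}|^2+\psi_{i-1}^2|\nabla f_i|^2 .$$
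Summing over $i$ and using $\int_Y\varphi_y\nabla\varphi_y\,dy=0$, we obtain
$$e_{g_0}(\Phi)=W+\psi_N^2\,e_{g_0}(\varphi)\le W+\beta(R),\qquad W:=\sum_{i=1}^N\psi_{i-1}^2|\nabla f_i|^2 .$$
Since $\sin f_i\ge\chi_i^{n/2}$ and $\psi_{i-1}\le1$, we have $\psi_{i-1}^2\chi_i^{n-2}\le(\xi_i^2)^{1-\frac2n}$. H\"older's inequality for sums and $\sum\xi_i^2\le1$ now give
$$W\le\Big(\frac{\pi n}4\Big)^2\sum_i(\xi_i^2)^{1-\frac2n}|\nabla\chi_i|^2\le\Big(\frac{\pi n}4\Big)^2\Big(\sum_i|\nabla\chi_i|^n\Big)^{\frac2n}.$$
(For $n=2$ the factors $(\xi_i^2)^{1-2/n}$ are read as $1$.) Moreover,
$$\int_M|\nabla\chi_i|^nv_{g_0}\le r_i^{-n}\,v(2r_i)\le\omega_n2^ne^{2nR}.$$
As $N\le kL/\theta^2$, it follows from \eqref{vol} that
$$\|W\|_{L^{n/2}}\le\Big(\frac{18\pi n}4\Big)^2e^{13R}\Big(\frac{\omega_nk}{\theta^2}\Big)^{\frac2n}\le3500\,\theta^{-2}e^{13R}\,n\,k^{\frac2n}.$$

\smallskip\noindent\emph{Conclusion.}
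The measure $e_g(\Phi)^{n/2}v_g$ is conformally invariant. Lemma \ref{small}, followed by the inequalities of H\"older and Minkowski, gives
$$(1-\theta)\,\bar\mu_k^g(\rho,\sigma)\le\|\sigma\|_{L^{\frac n{n-2}}(M,g)}\Big(\|W\|_{L^{n/2}(M,g_0)}+\beta(R)|M|_{g_0}^{\frac2n}\Big),$$
and \eqref{choice} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cond}]
Let $r$ be the largest number in $(0,R]$ such that $\omega_nr^ne^{nR}\le\theta^2|M|_{g_0}/k$. Balls of radius $r$ have volume at most $\theta^2|M|_{g_0}/k$, so Lemmas \ref{small} and \ref{cheng} give $(1-\theta)\mu_k^{g_0}(1,\sigma)\le\beta(r)$. If $r<R$, the inequality defining $r$ is an equality, and \eqref{vol} yields
$$\beta(r)\le\beta(R)+700\,\theta^{-2}e^{2R}\,n\Big(\frac k{|M|_{g_0}}\Big)^{\frac2n}.$$
This is trivially true for $r=R$ as well. We conclude by \eqref{choice}.
\end{proof}

\subsection{Upper bounds on surfaces}
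For a closed connected surface $\tilde M$ we put $\gamma=1-\frac12\chi(\tilde M)$. This is the genus when $\tilde M$ is orientable, and half the number of cross-caps otherwise. Any compact surface with smooth boundary becomes a domain of a closed surface once discs are glued along its boundary, so the next theorem applies to it.

\begin{thm}\label{surf}
Let $(\tilde M,g)$ be a closed connected surface, and let $M$ be either $\tilde M$ or a compact connected domain of $\tilde M$ with $C^1$ boundary. Let $\rho$ be a density on $M$ and $k\ge1$.

\noindent(i) With $c=7$ if $\tilde M$ is orientable and $c=15$ otherwise,
$$\bar\mu_k^g(\rho,1)\le8\pi\big(\sqrt k+c\sqrt\gamma\big)^2 .$$

\noindent(ii) If $\gamma\ge2k$, then, with a universal constant $C$,
$$\bar\mu_k^g(\rho,1)\le\pi\gamma\Big(1+\frac C{\log^2(\gamma/k)}\Big).$$
\end{thm}

For (i) we need to know that balls of a fixed radius contain no handle, however degenerate the conformal class may be. Let $r_0$ be defined by $\sinh r_0=1$. For a compact connected smooth domain $D\subset\tilde M$, let $\hat D$ be the closed surface obtained by gluing a disc to each boundary circle.

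\begin{lemma}\label{planar}
If $\gamma\ge1$, there is a metric $g_0$ conformal to $g$, of constant curvature $0$ or $-1$ and of area at most $4\pi\gamma$, with the following property. If $\tilde M$ is orientable and $D$ lies in a ball of radius $r_0$, then $\hat D$ is a sphere. If $\tilde M$ is not orientable and $D$ lies in a ball of radius $r_0/2$, then $\hat D$ is a sphere or a projective plane.
\end{lemma}

\begin{proof}
Suppose first that $\tilde M$ is orientable. If $\gamma\ge2$, take the hyperbolic metric, whose area is $4\pi(\gamma-1)$. If $\gamma=1$, take the flat metric whose lattice has second successive minimum $2r_0$. Its area is at most $4r_0^2<4\pi$.

Subdivide a loop in $B(y,r_0)$ finely and join the subdivision points to $y$ by minimizing geodesics. This shows that the image $G$ of $\pi_1(B(y,r_0))$ in $\pi_1(\tilde M)$ is generated by loops at $y$ of length less than $2r_0$. In the flat case these correspond to collinear lattice vectors, so $G$ is cyclic.

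In the hyperbolic case we use \cite[Theorem 8.3.1]{Bea}: if $\alpha$ and $\alpha'$ generate a non-elementary Fuchsian group without elliptic elements, then
$$\sinh\big(\tfrac12d(z,\alpha z)\big)\sinh\big(\tfrac12d(z,\alpha'z)\big)\ge1\qquad\text{for all }z\in\mathbb H^2 .$$
Any two of our generators thus generate an elementary subgroup of $\pi_1(\tilde M)$, so they commute. Hence $G$ is abelian, and again cyclic.

In both cases, any two closed curves in $B(y,r_0)$ have intersection number zero. Therefore $D$ has genus zero.

If $\tilde M$ is not orientable, choose $g_0$ of constant curvature so that its lift to the orientation cover is normalized as above. The preimage of a ball of radius $r_0/2$ is the union of two such balls. They are either disjoint or contained in one ball of radius $r_0$. So every component of the preimage of $D$ has genus zero, and $\hat D$ is covered by a sphere.
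\end{proof}

\begin{proof}[Proof of Theorem \ref{surf}]
(i) We may assume that $|\tilde M|_g=1$. Extend $V=\mu_k^g(\rho,1)\rho$ by zero to $\tilde M$. Then $\ind(\tilde M,g,V)\le k$ and $\Lambda:=\int Vv_g=\bar\mu_k^g(\rho,1)$. If $\gamma<1$, Theorem \ref{known} gives the result.

If $\gamma\ge1$, apply Proposition \ref{loc} on $\tilde M$ with the metric $g_0$ of Lemma \ref{planar}. Take $r=r_0$ in the orientable case and $r=r_0/2$ otherwise. Let $D_i$ be the components of $D$, and let $k_i=\ind(D_i,g,V')$, so that $\sum k_i\le k$. Extend $g$ from $D_i$ to any metric on $\hat D_i$, and extend $V'$ by zero. By Theorem \ref{known}, $\int_{D_i}V'v_g$ is at most $8\pi k_i$ if $\hat D_i$ is a sphere, and at most $8\pi k_i+4\pi$ if it is a projective plane.

In the orientable case only spheres occur. Summing over $i$ and letting $\delta\to0$, we get $\Lambda\le8\pi k+4\kappa\sqrt{4\pi\gamma\Lambda}$. For $X=\Lambda/8\pi$ this reads
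$$X\le k+2\sqrt2\,\kappa\sqrt{\gamma X},\qquad\text{whence}\qquad\sqrt X\le\sqrt k+2\sqrt2\,\kappa\sqrt\gamma .$$
Here $\kappa=\coth(r_0/2)=1+\sqrt2$, and $2\sqrt2\,\kappa<7$.

In the non-orientable case, $\tilde M$ contains at most $2\gamma$ disjoint M\"obius bands, so at most $2\gamma$ projective planes occur. The same computation applies with $k+\gamma$ in place of $k$ and $\kappa=\coth(r_0/4)<4.7$. It gives $\sqrt X\le\sqrt k+15\sqrt\gamma$.

\smallskip
(ii) Apply Theorem \ref{main} with the hyperbolic metric $g_0$ conformal to $g$:
$$\bar\mu_k^g(\rho,1)\le2C_\varepsilon k+(1+\varepsilon)\pi\gamma .$$
Put $t=\gamma/k$. If $t\ge e^{500}$, take $\varepsilon=(500/\log t)^2$. Then $C_\varepsilon=\sqrt t$, and $2C_\varepsilon k=2\gamma/\sqrt t\le C\gamma/\log^2t$. If $2\le t\le e^{500}$, take $\varepsilon=1$.
\end{proof}

\section{Extremal eigenvalues}\label{extremal}

Let $(M,g)$ be closed and connected. Its $k$-th conformal eigenvalue $\lambda_k^c(M,[g])$ is the supremum of $\lambda_k$ over the metrics of volume $1$ conformal to $g$. We write $\lambda_k^c(\Sp^n)$ in the case of the round sphere. Colbois and El Soufi \cite{CE03} proved that
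\begin{equation}\label{lower}
\lambda_k^c(M,[g])\ge\lambda_k^c(\Sp^n),\qquad\lambda_k^c(\Sp^2)\ge8\pi k .
\end{equation}

\begin{cor}\label{asympt}
(i) Every conformal class on a closed surface satisfies
$$8\pi k\le\lambda_k^c(M,[g])\le8\pi\big(\sqrt k+c\sqrt\gamma\big)^2,$$
with $c$ as in Theorem \ref{surf}. In particular, $\Lambda_k(\gamma)/8\pi k\to1$ as $\gamma/k\to0$.

\noindent(ii) For $k\ge1$, one has $\Lambda_k(\gamma)/\pi\gamma\to1$ as $\gamma/k\to\infty$.
\end{cor}

\begin{proof}
The upper bounds are given by Theorem \ref{surf}, and the lower bound in (i) is \eqref{lower}. For (ii), we use the existence of closed orientable hyperbolic surfaces of genus $\gamma$ with $\lambda_1\ge\frac14-o(1)$ as $\gamma\to\infty$. This is due to Hide and Magee \cite{HM}; see \cite{AM} for a statement covering all large genera. These surfaces have area $4\pi(\gamma-1)$, so $\Lambda_k(\gamma)\ge\Lambda_1(\gamma)\ge(1-o(1))\pi\gamma$.
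\end{proof}

In higher dimensions, too, the growth of the conformal spectrum is that of the sphere.

\begin{thm}\label{weyl}
Let $n\ge3$ and $a_n=\sup_{k\ge1}k^{-\frac2n}\lambda_k^c(\Sp^n)$. For every closed connected $(M,g_0)$ of dimension $n$ there is a constant $C$ such that
$$0\le\lambda_k^c(M,[g_0])-\lambda_k^c(\Sp^n)\le Ck^{\frac4{3n}}\qquad(k\ge1).$$
Moreover,
$$\lim_{k\to\infty}k^{-\frac2n}\lambda_k^c(M,[g_0])=a_n,$$
and $a_n/n$ lies between two positive universal constants.
\end{thm}

We use two facts proved by Vinokurov \cite[Theorem 1.4]{Vin}. First, for every metric $g'$ conformal to the round one and every density $\rho$,
\begin{equation}\label{vin}
\bar\mu_k^{g'}(\rho,1)\le\lambda_k^c(\Sp^n)\,|\Sp^n|_{g'}^{1-\frac2n}.
\end{equation}
Second, the sequence $\lambda_k^c(\Sp^n)^{n/2}$ is superadditive.

\begin{proof}[Proof of Theorem \ref{weyl}]
Rescale $g_0$ so that $Ric_{g_0}\ge-(n-1)g_0$. Below, $C$ denotes various constants depending only on $(M,g_0)$. Let $g=\phi^2g_0$ have volume $1$. Apply Proposition \ref{loc} to the constant potential $V=\Lambda=\lambda_k(M,g)$, with $r$ small and in particular less than the injectivity radius of $g_0$.

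Using normal coordinates and translations, identify the components of $D$ with disjoint domains of $\R^n$. On these domains $g_0$ and the Euclidean metric $g_E$ agree up to a factor $1+Cr^2$. After stereographic projection, $\phi^2g_E$ extends from $D$ to a metric $g'$ on $\Sp^n$ which is conformal to the round one and has volume at most $1+Cr^2$. For $u\in H^1(\Sp^n)$,
$$\int_D|\nabla u|_g^2\,v_g\le(1+Cr^2)\int_{\Sp^n}|\nabla u|_{g'}^2\,v_{g'} .$$
With this same constant, define $V''$ by $V''v_{g'}=(1+Cr^2)^{-1}V'v_g$ on $D$, and by zero elsewhere. Then $\ind(\Sp^n,g',V'')\le k$. Theorem \ref{known}(i) and \eqref{vin} bound the integral of $V''$. Letting $\delta\to0$, we obtain
$$\Lambda\le(1+Cr^2)\,\lambda_k^c(\Sp^n)+\frac Cr\sqrt\Lambda .$$
By Theorem \ref{main}, both $\Lambda$ and $\lambda_k^c(\Sp^n)$ are at most $Ck^{2/n}$. Take for $r$ a small multiple of $k^{-\frac1{3n}}$, and then take the supremum over $g$. Together with \eqref{lower}, this proves the first assertion.

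By superadditivity and Fekete's lemma, $k^{-2/n}\lambda_k^c(\Sp^n)$ converges to $a_n$, which gives the limit. Finally, Theorem \ref{main} with $\varepsilon=1$ gives $a_n\le C_1n$, while the classical Weyl law and \eqref{vol} give $a_n\ge4\pi^2\omega_n^{-2/n}\ge\frac{2\pi}en$.
\end{proof}

\section{Examples}\label{examples}

The first examples show that the constants of Theorems \ref{main} and \ref{cond} are optimal already for $g=g_0$ and constant weights.

\begin{prop}\label{optimal}
Fix $n\ge2$. Suppose that
$$\lambda_k(M,g_0)\le A\Big(\frac k{|M|_{g_0}}\Big)^{\frac2n}+B$$
for all $k\ge1$ and all closed $n$-manifolds with $Ric_{g_0}\ge-(n-1)g_0$. Then $A\ge\frac{2\pi}en$ and $B\ge\frac{(n-1)^2}4$. If $n=2$, then $B>\frac14$.
\end{prop}

\begin{proof}
The bound on $A$ follows from the Weyl law, as above. Let $M_j$ be a tower of finite normal covers of a closed hyperbolic manifold, with injectivity radius tending to infinity. For $\lambda>0$, let $k_j$ be the number of eigenvalues of $M_j$ in $[0,\lambda]$. By the limit multiplicity theorem \cite{DW,Don}, $k_j/|M_j|$ converges to the Plancherel measure $P(\lambda)$ of $[0,\lambda]$ in $\mathbb H^n$. Since $\lambda_{k_j}(M_j)>\lambda$, we get
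$$\lambda\le A\,P(\lambda)^{\frac2n}+B .$$
As $P$ vanishes at $(n-1)^2/4$, this proves the bound on $B$. For $n=2$,
$$P(\lambda)=\frac1{4\pi}\int_{1/4}^\lambda\tanh\Big(\pi\sqrt{t-\tfrac14}\Big)dt=o\big(\lambda-\tfrac14\big)\qquad\text{as }\lambda\downarrow\tfrac14,$$
which rules out $B=\frac14$.
\end{proof}

\begin{rem}
The same surfaces show that no inequality $\Lambda_k(\gamma)\le Ak+\pi\gamma$ holds for all $k$ and $\gamma$. In particular, the sum $8\pi k+\pi\gamma$ of the two leading terms in Theorem \ref{surf} is not an upper bound, and some remainder is necessary.
\end{rem}

We end with Question (3), which corresponds to $p=1$ in the next statement. When $\rho$ is also allowed to vary, the threshold $\frac n{n-2}$ was observed in \cite[Section 1.1]{Vin}.

\begin{thm}\label{negative}
Let $(M,g_0)$ be a compact connected manifold of dimension $n\ge2$, and let $1\le p<\frac n{n-2}$ (any finite $p\ge1$ if $n=2$). There exist metrics $g_j$ of volume $1$ conformal to $g_0$, and smooth conductivities $\sigma_j$ with $\int_M\sigma_j^p\,v_{g_j}=1$, such that $\mu_1^{g_j}(1,\sigma_j)\to\infty$.
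\end{thm}

\begin{proof}
In a fixed coordinate cube in the interior of $M$, take the closed coordinate balls of small radius $r$ centered on a lattice of mesh $3r$. Let $K$ be their union. There is $c>0$, independent of $r$, such that $|K|_{g_0}\ge c$ and each ball has first Dirichlet eigenvalue at least $cr^{-2}$. The set $M\setminus K$ is connected.

Choose a smooth function $\psi\ge0$ whose zero set is $K$. With $a=n-p(n-2)>0$ and $T>0$, put
$$\tau=1+T\psi,\qquad\phi=\tau^{-p/a},\qquad g=\phi^2g_0,\qquad\sigma=\tau\phi^{2-n}.$$
Then $\phi\le1$, with equality on $K$, and
\begin{equation}\label{norm}
c\le|M|_g\le|M|_{g_0},\qquad\int_M\sigma^pv_g=\int_M\tau^p\phi^a\,v_{g_0}=|M|_{g_0}.
\end{equation}
Since $|\nabla u|_g^2\,\sigma\,v_g=|\nabla u|_{g_0}^2\,\tau\,v_{g_0}$ and $v_g\le v_{g_0}$, we have $\mu_1^g(1,\sigma)\ge\mu_1^{g_0}(1,\tau)$.

The last quantity is nondecreasing in $T$. We claim that its limit $\ell$ as $T\to\infty$ is at least $cr^{-2}$. We may assume that $\ell$ is finite. Along a subsequence, the normalized eigenfunctions then converge weakly in $H^1(M)$ and strongly in $L^2(M)$ to a function $u$ with
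$$\int_Mu\,v_{g_0}=0,\quad\int_Mu^2v_{g_0}=1,\quad\int_M|\nabla u|^2v_{g_0}\le\ell,\quad\int_M\psi|\nabla u|^2v_{g_0}=0 .$$
So $u$ equals a constant $b$ on $M\setminus K$, and $u-b$ satisfies the Dirichlet condition on each ball. Hence
$$\ell\ge cr^{-2}\int_M(u-b)^2v_{g_0}\ge cr^{-2}.$$

For large $T$ we therefore have $\mu_1^g(1,\sigma)\ge\frac12cr^{-2}$. By \eqref{norm}, rescaling $g$ and $\sigma$ to the required normalization changes this eigenvalue by a factor bounded below independently of $r$ and $T$. It remains to let $r\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} N. Anantharaman and L. Monk, \emph{Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II}, arXiv:2502.12268.

\bibitem{Bea} A. F. Beardon, \emph{The geometry of discrete groups}, Graduate Texts in Mathematics 91, Springer, 1983.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Volume et entropie minimale des espaces localement sym\'etriques}, Invent. Math. 103 (1991), 417--445.

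\bibitem{Can} R. Caniato, \emph{Topology, Morse index, and area of minimal surfaces in three-manifolds}, arXiv:2609.32001.

\bibitem{CCGGP} M. Charikar, C. Chekuri, A. Goel, S. Guha and S. Plotkin, \emph{Approximating a finite metric by a small number of tree metrics}, Proc. 39th IEEE FOCS (1998), 379--388.

\bibitem{Ch} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. 143 (1975), 289--297.

\bibitem{CE03} B. Colbois and A. El Soufi, \emph{Extremal eigenvalues of the Laplacian in a conformal class of metrics: the ``conformal spectrum''}, Ann. Global Anal. Geom. 24 (2003), 337--349.

\bibitem{CE} B. Colbois and A. El Soufi, \emph{Spectrum of the Laplacian with weights}, Ann. Global Anal. Geom. 55 (2019), 149--180; arXiv:1606.04095.

\bibitem{CES} B. Colbois, A. El Soufi and A. Savo, \emph{Eigenvalues of the Laplacian on a compact manifold with density}, Comm. Anal. Geom. 23 (2015), 639--670.

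\bibitem{DW} D. L. DeGeorge and N. R. Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$, I and II}, Ann. of Math. 107 (1978), 133--150, and 109 (1979), 477--495.

\bibitem{Don} H. Donnelly, \emph{On the spectrum of towers}, Proc. Amer. Math. Soc. 87 (1983), 322--329.

\bibitem{GNS} A. Grigor'yan, N. Nadirashvili and Y. Sire, \emph{A lower bound for the number of negative eigenvalues of Schr\"odinger operators}, J. Differential Geom. 102 (2016), 395--408.

\bibitem{GNY} A. Grigor'yan, Y. Netrusov and S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surveys in Differential Geometry IX (2004), 147--217.

\bibitem{Has} A. Hassannezhad, \emph{Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem}, J. Funct. Anal. 261 (2011), 3419--3436.

\bibitem{HM} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. 198 (2023), 791--824.

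\bibitem{Kang} F. Kang, \emph{An upper bound for the second conformal eigenvalue on 2-tori}, arXiv:2612.02700.

\bibitem{KLO} C.-Y. Kao, R. Lai and B. Osting, \emph{Maximization of Laplace--Beltrami eigenvalues on closed Riemannian surfaces}, ESAIM Control Optim. Calc. Var. 23 (2017), 685--720.

\bibitem{Kar} M. Karpukhin, \emph{Index of minimal spheres and isoperimetric eigenvalue inequalities}, Invent. Math. 223 (2021), 335--377.

\bibitem{KNPP} M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich, \emph{An isoperimetric inequality for Laplace eigenvalues on the sphere}, J. Differential Geom. 118 (2021), 313--333.

\bibitem{KNPP2} M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich, \emph{Conformally maximal metrics for Laplace eigenvalues on surfaces}, Surveys in Differential Geometry XXIV; arXiv:2003.02871.

\bibitem{KV} M. Karpukhin and D. Vinokurov, \emph{The first eigenvalue of the Laplacian on orientable surfaces}, Math. Z. 301 (2022), 2733--2746.

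\bibitem{Kor} N. Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. 37 (1993), 73--93.

\bibitem{Kro} P. Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space}, J. Funct. Anal. 106 (1992), 353--357.

\bibitem{LN} J. R. Lee and A. Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. 160 (2005), 59--95.

\bibitem{Ros} A. Ros, \emph{First eigenvalue of the Laplacian on compact surfaces for large genera}, Math. Z. 305 (2023).

\bibitem{Vin} D. Vinokurov, \emph{Eigenvalue optimization in higher dimensions and $p$-harmonic maps}, arXiv:2601.17896.

\bibitem{YY} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 7 (1980), 55--63.

\end{thebibliography}

\end{document}
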